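\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\O{{\cal O}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\o{\omega}
\def\p{\partial}
\def\one{{\bf 1}}
\def\st#1{\par\medskip\noindent{\bf #1}\ }
\def\sect#1{\par\bigskip\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\def\pf{\par\smallskip\noindent{\bf Proof.}\ }
\def\qed{\ \ \ $\Box$\par\medskip}

\begin{document}
\title{\large\bf POLYNOMIAL BOUND ON THE COMPLEXITY OF LIMITS OF
DEPTH FOUR CIRCUITS OF BOUNDED FAN-IN}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that limits of depth four algebraic circuits of bounded top and
bottom fan-in, and limits of sums of powers of polynomials of bounded degree,
are computed exactly by circuits of polynomial size. This answers a question
of Dutta, Dwivedi and Saxena.
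\end{abstract}

\sect{0. Introduction.}

The work of B\"urgisser [Bu] and of Mulmuley and Sohoni [MS] raised the
question whether a limit of easily computable polynomials is itself easily
computable, that is, whether $\overline{\rm VP}={\rm VP}$. A limit is always
attained along an arc in the space of constants of the circuit. But the
constants may have poles along the arc, and the known bounds for the orders
of these poles are exponential. Results which remove the limit at a moderate
cost are called debordering theorems; see the survey [DL].

Polynomial bounds are known only for special circuits. Limits of sums of
powers of {\em linear} forms have small algebraic branching programs, by an
argument based on Nisan's theorem [Ni] (see [BDI], [DL]). Dutta, Dwivedi and
Saxena [DDS] proved the same for limits of sums of $k$ products of linear
functions, $k$ being fixed, and more generally of $k$ products of sums of
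univariate polynomials. When the linear functions are replaced by polynomials
of a fixed degree $\d$, one gets the classes
$\overline{\Sigma\wedge\Sigma\Pi^{[\d]}}$ and
$\overline{\Sigma^{[k]}\Pi\Sigma\Pi^{[\d]}}$. For these, [DDS] gives hitting
sets of quasipolynomial size and asks for a debordering theorem. To our
knowledge, no polynomial bound was known even for limits of sums of powers of
quadratic forms, or of sums of two products of quadratic polynomials.

Theorem 0.2 below (Corollaries 4.4 and 5.2 in the text) shows that both
classes are contained in VP, for all fixed $k$ and $\d$. The approach comes
from Grigoriev's work on zeros of Abelian integrals [Gr]. He replaces a family
of functions by the differential equation obtained from it by Cramer's rule.
He then shows that this equation is not singularly perturbed along any arc in
the parameter space, even where the formulas which define it degenerate, so
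that estimates read off from the equation are uniform. We apply this to
circuit size in place of the number of zeros. The circuit diverges along the
arc, but its differential equation converges, and we compute the limit
polynomial by integrating the limit equation.

\medskip
Let us state the results precisely. We work over $\C$, with variables
$x=(x_1,..,x_n)$. The {\em complexity} $L(f)$ of $f\in\C[x]$ is the least
number of additions, subtractions and multiplications needed to obtain $f$
from the variables and from arbitrary complex constants. A sequence of
polynomials is in VP if the number of variables, the degree and the complexity
grow polynomially. Limits are taken coefficientwise.

\st{Definition 0.1.} Let $s,\d$ be positive integers. A polynomial $f$ is
{\em of type $(s,\d)$} if for all $M,E\geq1$ and every affine map
$\ell:\C^M\to\C^n$
$$
0.1)\qquad \dim\ {\rm span}\,\{(\p^\b f)\circ\ell:\ |\b|\leq E\}\ \leq\
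s\binom{M+\d E}{M}.
$$

The left side of 0.1) is, up to inessential changes, the measure of {\em affine
projections of partials} of Garg, Kayal and Saha [GKS], a relative of Kayal's
shifted partial derivatives [Ka].

\st{Theorem 0.2.} {\it Let $f\in\C[x_1,..,x_n]$, and let $k,m,s,\d\geq1$.

i) If $f$ is a limit of polynomials $\sum_{i=1}^k\prod_{j=1}^m q_{ij}$ with
$\deg q_{ij}\leq\d$, then
$$
L(f)\ \leq\ (2nmk\d)^{O(k^{14}\d^6)}.
$$

ii) If $f$ is a limit of polynomials $\sum_{i=1}^s c_iq_i^{e_i}$ with
$c_i\in\C$, $\deg q_i\leq\d$ and $e_i\leq m$, then}
$$
L(f)\ \leq\ (2nms\d)^{O(\d^6)}.
$$

Both parts rest on the following statement (Theorem 4.3 and Proposition 4.5
in the text). The inequalities 0.1) are normally used to prove lower bounds.
It turns out that they also imply an upper bound.

\st{Theorem 0.3.} {\it Let $f\in\C[x_1,..,x_n]$ be of type $(s,\d)$ and of
degree at most $d$, and let $N\geq\max(n,d,s,2)$. Then
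$L(f)\leq N^{O(\d^6)}$. Moreover, given $n,d,s,\d$ and a black box which
evaluates $f$, a randomized algorithm finds a circuit of this size for $f$
with probability at least $2/3$, using $N^{O(\d^6)}$ evaluations, arithmetic
operations and tests for zero.}

\st{Remark 0.4.} The limits in i) are far from being sums of $k$ products.
Following Kumar [Ku], note that $1+\e q^e$ splits into $e$ factors which are
linear in $q$, and that
$\e^{-1}(\prod_i(1+\e q_i^e)-1)\to\sum_iq_i^e$. So $k=2$ already gives all
sums of powers. For $\d=1$, the exponent in [DDS] is exponential in $k$, while
ours is polynomial. On the other hand, [DDS] produces branching programs, and
we produce only circuits. We do not construct hitting sets.

\st{Remark 0.5.} We do not settle whether $\overline{\rm VP}={\rm VP}$, and
removing the restriction on $\d$ would be a large step towards that question.
By depth reduction ([Tav], [GKKS]), a polynomial of degree $d$ from VP is a sum
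of $n^{O(\sqrt d)}$ powers of polynomials of degree at most $\sqrt d$. A bound
in ii) which is polynomial in the size of the approximating circuits,
uniformly in $\d$, would thus give circuits of size $n^{O(\sqrt d)}$ for all
of $\overline{\rm VP}$.

\st{Remark 0.6.} By Theorem 0.3, sums of powers of polynomials of bounded
degree can be learned with polynomially many arithmetic operations in the worst
case, whatever the exponents and the number of summands. The algorithm of [GKS]
assumes nondegeneracy, and that of [ST] assumes high exponents; see also [KST].
The algorithms of [GKS] and [ST] return a sum of powers, whereas ours returns
a general circuit.

\medskip
The article is organized as follows. In section 1 we show that the type of a
polynomial, and the linear differential system of a space of polynomials,
survive passage to the limit. The second fact is the form of Grigoriev's
regularity which we need. It is proved by choosing a basis which stays
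independent in the limit, as in [Y] and [BNY].

In section 2 we bound the complexity of a solution of a first order system.
The method, which recovers one homogeneous component after another by Euler's
formula, is that of [GKSS]. Applied directly to an equation of high order, it
keeps track of all derivatives of lower order, and there are too many of these.

Sections 3 and 4 overcome this difficulty and contain the main new step.
For a polynomial of type $(s,\d)$ we construct a closed nonlinear system in
only polynomially many of its derivatives. The division of derivatives into
those which are solved for and those which remain free, and the role of generic
coordinates, are classical in the theory of Riquier and Janet (see [Se]).
Our count of free derivatives is related to the count of monomials with few
divisors in [FGS].

In section 5 we show that the coefficients of the limit system for a sum of
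products are quotients of series whose truncations have small type. Logarithmic
derivatives are used for a similar purpose in [DDS]. Determinants of
derivatives of products appear in [ASSS] and [KPT], and Wronskians were recently
used in [Bea] to construct hitting sets.

Throughout, the constants implied by $O(\cdot)$ are absolute, and logarithms
are to base 2.

\sect{1. Differential relations which survive passage to the limit.}

Let $\O=\C[[\e]]$ and $K=\C((\e))$. If $z$ is a polynomial or a power series
in $x$ with coefficients in $\O$, then $\bar z$ denotes its value at $\e=0$,
which we call its reduction. Limits are described by arcs, according to the
following standard fact (see [BCS], section 20.6, and [Bu]).

\st{Lemma 1.1.} {\it Let $\Phi:\C^a\to\C^b$ be a polynomial map, and let $y$
lie in the closure of its image. Then there exists $\l\in K^a$ such that
$\Phi(\l)$ lies in $\O^b$ and has reduction $y$.}

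\medskip
Definition 0.1 makes sense for $f\in K[x]$. In that case the span is taken over
$K$, and the map $\ell$ still has complex coefficients.

\st{Lemma 1.2.} {\it i) A linear combination of polynomials of types
$(s_1,\d)$ and $(s_2,\d)$ is of type $(s_1+s_2,\d)$.

ii) The polynomials of type $(s,\d)$ and of degree at most $d$ form a closed
set. If $z\in\O[x]$ is of type $(s,\d)$ over $K$, then $\bar z$ is of type
$(s,\d)$.

iii) Let $p,q$ have degree at most $\d$, and let $\varphi$ be a polynomial in
one variable of degree at most $e$, all over $\C$ or all over $K$. Then
$\varphi(q)$ is of type $(e+1,\d)$, and $p\,\varphi(q)$ is of type $(e+1,2\d)$.}

\pf Part i) is clear. For fixed $M,E,\ell$, condition 0.1) is the vanishing of
the minors of a certain order of a matrix whose entries are $\C$-linear forms
in the coefficients of $f$. This gives ii). For iii), induction on $E$ shows
that a derivative of $p\,\varphi(q)$ of order at most $E$ has the form
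$\sum_{i=0}^ep_iq^i$ with $\deg p_i\leq\deg p+\d E$. The polynomials
$p_i\circ\ell$ lie in a space of dimension $\binom{M+\deg p+\d E}{M}$. Now take
$p=1$ for the first assertion, and use $\deg p\leq\d E$ for the second.\qed

For $y=(y_1,..,y_r)$ and a tuple of multi-indices $\Omega=(\a_1,..,\a_r)$, put
$$
W_\Omega(y)=\det\,(\p^{\a_i}y_j)_{ij}.
$$
Let $\Omega(j,\o)$ be the tuple obtained from $\Omega$ by replacing $\a_j$ with
$\o$. If $W_\Omega(y)\neq0$, then by Cramer's rule every linear combination
$z$ of $y_1,..,y_r$ with constant coefficients satisfies
$$
1.1)\qquad \p^\o z=\sum_{j=1}^r
\frac{W_{\Omega(j,\o)}(y)}{W_\Omega(y)}\ \p^{\a_j}z
$$
for every $\o$. The coefficients of 1.1) depend only on the space spanned by
$y$. The next proposition says that, for a suitable $\Omega$, they are regular
at $\e=0$, however badly a given basis of that space may degenerate. In the
language of [Gr], the system is not singularly perturbed.

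\st{Proposition 1.3.} {\it Let $V\subset K[x]$ be a $K$-linear space of finite
dimension $r\geq1$. There exist a basis $y_1,..,y_r\in\O[x]$ of $V$, and a
tuple $\Omega=(\a_1,..,\a_r)$ with $\a_1=0$ and $|\a_i|<r$, such that
$W_\Omega(\bar y)\neq0$, and such that the reduction $f$ of any element of
$V\cap\O[x]$ satisfies, for every $\o$,}
$$
1.2)\qquad \p^\o f=\sum_{j=1}^r
\frac{W_{\Omega(j,\o)}(\bar y)}{W_\Omega(\bar y)}\ \p^{\a_j}f.
$$

\pf The $\O$-module $\Lambda=V\cap\O[x]$ spans $V$ and is contained in a free
module of finite rank. So it is free of rank $r$; let $y_1,..,y_r$ be a basis.
If $\sum c_j\bar y_j=0$ with $c_j\in\C$, then $\e^{-1}\sum c_jy_j\in\Lambda$,
which forces all $c_j=0$. Thus the $\bar y_j$ are linearly independent over
$\C$, and they span the reductions of all elements of $\Lambda$.

Let $S_h\subset\C(x)^r$ be the $\C(x)$-span of the vectors $\p^\a\bar y$,
$|\a|\leq h$. By linear independence the vectors $\p^\a\bar y(0)$ span $\C^r$,
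so $S_h=\C(x)^r$ for large $h$. If $S_{h+1}=S_h$, then $S_h$ is stable under
differentiation, and so it is the whole space. Since $\dim S_0=1$, we get
$S_{r-1}=\C(x)^r$. Complete $\bar y$ to a basis by derivatives of order less
than $r$. This gives $\Omega$, and 1.2) is 1.1) for $\bar y$.\qed

\sect{2. A bound on the complexity of solutions of differential systems.}

By a {\em program} of size $S$ we mean a sequence of $S$ operations
$+,-,\times,\div$, each applied to inputs, constants or earlier results. We use
two facts about programs.

First, a determinant of order $\rho\geq1$ is computed without divisions in
$O(\rho^4)$ operations [Be]. Second, let $R$ be a commutative $\C$-algebra.
One operation in the ring $R[t_1,..,t_w]/(t_1^{k_1+1},..,t_w^{k_w+1})$ amounts
to $O(\kappa^2)$ operations on coefficients, where $\kappa=\prod(k_l+1)$.
This includes division by an element with invertible constant term. The
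coefficients of the quotient are found recursively, and one divides only by
that constant term.

For a power series $U$, let $[U]_h$ be its homogeneous component of degree $h$,
and let $[U]_{\leq d}=\sum_{h\leq d}[U]_h$.

\st{Lemma 2.1.} {\it Let $U_1,..,U_a\in\C[[x]]$ and $d\geq1$. Suppose that a
program of size $S$, with inputs $x_1,..,x_n,U_1,..,U_a$, divides only by series
with nonzero constant term, and computes all the derivatives $\p_iU_j$ up to
terms of degree at least $d$. Then all the $[U_j]_{\leq d}$ are computed by one
circuit without divisions, of size $O(d^2S+dna)$.}

\pf We compute the components of degree $h$ of all the $U_j$ and of all results
of the program, for $h=0,1,..,d$. For $h=0$ they are constants. Suppose that
this has been done in degrees less than $h$. By Euler's formula,
$$
[U_j]_h=\frac1h\sum_{i=1}^nx_i\,[\p_iU_j]_{h-1},
$$
and the components on the right are available. Now go through the program in
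order. The component of degree $h$ of a sum, a difference or a product costs
$O(h)$ operations. So does that of a quotient $w=y/z$, since
$$
[w]_h=[z]_0^{-1}\Big([y]_h-\sum_{i<h}[w]_i[z]_{h-i}\Big)
$$
and $[z]_0^{-1}$ is a constant. Summing over $h$ gives the bound.\qed

Note that this circuit is constructed explicitly from the program and the
numbers $U_j(0)$.

\sect{3. Construction of differential equations for polynomials of small type.}

In this section and the next, $f\in\C[x]$ is of type $(s,\d)$ and of degree at
most $d$, where $d\geq1$, and $N\geq\max(n,d,s,2)$.

We first introduce an order on multi-indices. Let $\one_1,..,\one_n$ be the
standard basis of $\Z^n$, and put $\one_0=0$. For $\mu,\g\in\Z^n$ write
$\mu\preceq\g$ if
$$
\sum_{i\geq j}\mu_i\ \leq\ \sum_{i\geq j}\g_i,\qquad j=1,..,n,
$$
and write $\mu\prec\g$ if in addition $\mu\neq\g$. This partial order is
invariant under translations, and $\one_i\prec\one_j$ for $0\leq i<j\leq n$.

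A multi-index $\g\in\Z_{\geq0}^n$ can be recorded as the partition
$\l_1\geq\l_2\geq\ldots$ in which the part $i$ occurs $\g_i$ times, followed by
zeros. Then $\mu\preceq\g$ means that each part of $\mu$ is at most the part of
$\g$ in the same position. Let $b(\g)$ be the number of multi-indices
$\mu\preceq\g$. We have
$$
3.1)\qquad |\g|+1\leq\prod_i(\g_i+1)\leq b(\g),\qquad
b(e\one_m)=\binom{m+e}{m},\qquad b(\g+\g')\leq b(\g)b(\g').
$$
For the last inequality, split the parts of $\mu\preceq\g+\g'$ according to
whether the part of $\g+\g'$ in the same position comes from $\g$ or from $\g'$.
This writes $\mu$ as the sum of a multi-index below $\g$ and one below $\g'$.

We consider the derivatives of $f$ at all points and in all directions at once.
A {\em frame} is a tuple $g=(v_0,v_1,..,v_n)$ of vectors in $\C^n$. The frames
form a vector space $G$. Put
$$
f_g(x)=f(v_0+x_1v_1+..+x_nv_n),\qquad u_\g(g)=(\p^\g f_g)(0).
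$$
Each $u_\g$ is a polynomial on $G$ of degree at most $d$, and $u_\g=0$ for
$|\g|>d$. For $0\leq i<j\leq n$, let $D_{ij}$ be the derivation of $\C[G]$ which
differentiates with respect to $v_i$ in the direction $v_j$. The number
$u_\g(g)$ is the value of the symmetric multilinear form $f^{(|\g|)}(v_0)$ on
the vectors $v_1,..,v_n$, repeated $\g_1,..,\g_n$ times. Hence
$$
3.2)\qquad D_{0j}u_\g=u_{\g+\one_j},\qquad
D_{ij}u_\g=\g_i\,u_{\g-\one_i+\one_j}\quad(i\geq1),
$$
where the last expression is zero if $\g_i=0$.

\st{Definition 3.1.} A {\em pattern} is a family of disjoint nonempty sets
$P_j\subset\{1,..,n\}$, called blocks, together with integers $e_j\geq0$ and a
division of the blocks into {\em row} blocks and {\em column} blocks. Put
$$
\nu_j=\binom{|P_j|-1+e_j}{e_j},\qquad M=\sum_{\rm row}|P_j|,\qquad
E=\sum_{\rm column}e_j.
$$
The pattern is {\em admissible} if
$$
3.3)\qquad \min\Big(\prod_{\rm row}\nu_j,\ \prod_{\rm column}\nu_j\Big)\ >\
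s\binom{M+\d E}{M}.
$$
Its {\em corner} is the multi-index $\g^0=\sum_je_j\one_{\max P_j}$.

\medskip
Note that 3.3) forces $M,E\geq1$. Let ${\cal R}$ be the set of multi-indices
which are supported on the row blocks and have degree $e_j$ in each row block
$P_j$. Define ${\cal C}$ in the same way from the column blocks. The two
products in 3.3) are $|{\cal R}|$ and $|{\cal C}|$. The sums $\a+\b$, where
$\a\in{\cal R}$ and $\b\in{\cal C}$, are distinct and satisfy
$\a+\b\preceq\g^0$. In particular $|{\cal R}||{\cal C}|\leq b(\g^0)$. Write
$\g^0=\a^*+\b^*$. Consider the matrix
$$
H(g)=(u_{\a+\b}(g))_{\a\in{\cal R},\,\b\in{\cal C}},
$$
and let $H'(g)$ be obtained from it by deleting the row $\a^*$ and the column
$\b^*$.

\st{Proposition 3.2.} {\it Let the pattern be admissible, and let $\rho$ be the
maximal rank of $H(g)$, $g\in G$. Then $H'$ has a minor $\Delta$ of order
$\rho$ which is not identically zero. For any such minor there is an identity
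$$
3.4)\qquad \Delta\cdot u_{\g^0}=\Theta
$$
on $G$, in which $\Delta$ and $\Theta$ are computed from the $u_\mu$,
$\mu\prec\g^0$, by $O(b(\g^0)^2)$ operations without division.}

\pf Let $\ell:\C^M\to\C^n$ be the restriction of $x\mapsto v_0+\sum x_iv_i$ to
the coordinate subspace of the row blocks. The column $\b$ of $H(g)$ consists of
derivatives at the origin of the restriction of $\p^\b f_g$ to this subspace.
That restriction is a linear combination of the polynomials
$(\p^{\b'}f)\circ\ell$, $|\b'|=E$. So 0.1) and 3.3) give
$\rho<\min(|{\cal R}|,|{\cal C}|)$.

Take $g$ for which $H(g)$ has rank $\rho$. Then $H(g)$ is the matrix of the
bilinear form
$$
(p,p')\ \mapsto\ \big(p(\p)p'(\p)f_g\big)(0),
$$
where $p$ lies in the span of the monomials $\xi^\a$, $\a\in{\cal R}$, and $p'$
lies in the span of the $\xi^\b$, $\b\in{\cal C}$. Choose nonzero elements $p$
and $p'$ of its left and right kernels.

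Make an invertible linear change $\eta_i=\sum_lc_{il}\xi_l$ within each block,
and let $\tilde g$ be the frame with $\tilde v_i=\sum_lc_{il}v_l$ in the blocks
and with the other vectors unchanged. Then $H(\tilde g)$ is the matrix of the
same form in the bases $\eta^\a$, $\eta^\b$. Since $p$ is homogeneous in each
row block, its coefficient at $\eta^{\a^*}$ is its value at the point where the
$\eta_{\max P_j}$ equal 1 and the other $\eta_i$ vanish. For a generic change
this value is nonzero, and likewise for $p'$. The row $\a^*$ of $H(\tilde g)$ is
then a linear combination of the other rows, and the column $\b^*$ is a linear
combination of the other columns. So $H'(\tilde g)$ has rank $\rho$.

Now border the submatrix which defines $\Delta$ by the row $\a^*$ and the column
$\b^*$, placed last. The resulting determinant has order $\rho+1$, so it
vanishes identically. It equals $\Delta u_{\g^0}-\Theta$, where $-\Theta$ is the
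same determinant with the entry $u_{\g^0}$ replaced by zero. (If $\rho=0$, then
$\Delta=1$ and $\Theta=0$.) All the other entries are $u_\mu$ with
$\mu\prec\g^0$. The bound on the number of operations follows from
$(\rho+1)^2\leq b(\g^0)$.\qed

Since 3.4) holds for all frames, it can be differentiated with respect to the
directions as well as the point. This solves for every derivative above the
corner.

\st{Proposition 3.3.} {\it In the situation of Proposition 3.2, let
$\g\succeq\g^0$. Then $u_\g$ is computed from the $u_\mu$, $\mu\prec\g$, by a
program of size $O(b(\g)^8)$ in the ring $\C[G][1/\Delta]$, which divides only
by $\Delta$.}

\pf Let $\l$ and $\l^0$ be the partitions of $\g$ and $\g^0$, both taken of
length $|\g|$, so that $\l^0_h\leq\l_h$ for all $h$. Let
$(i_1,j_1),..,(i_w,j_w)$ be the distinct pairs $(\l^0_h,\l_h)$ with
$\l^0_h<\l_h$, and let $k_1,..,k_w$ be their multiplicities. Put
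$D_l=D_{i_lj_l}$.

We first bound $\kappa=\prod(k_l+1)$. Both sequences are nonincreasing, so the
positions of a given pair form an interval. Call a maximal interval on which a
sequence is constant a run. At the first position of a pair there begins a run
of $\l$ or a run of $\l^0$, and this run contains all positions of the pair.
Different pairs give different runs. The runs have lengths $\g_i$ and $\g^0_i$,
except for the run of zeros of $\l^0$. So by 3.1)
$$
\kappa\ \leq\ (|\g|+1)\prod_i(\g_i+1)\prod_i(\g_i^0+1)\ \leq\ b(\g)^3.
$$

Exponentials of derivations are multiplicative. Hence
$$
\Psi(\phi)=\exp(t_1D_1)\cdots\exp(t_wD_w)\phi=
\sum_{0\leq a_l\leq k_l}\frac{t^a}{a!}\,D_1^{a_1}\cdots D_w^{a_w}\phi
$$
is a ring homomorphism from $\C[G]$ to
$\C[G][t]/(t_1^{k_1+1},..,t_w^{k_w+1})$. Put
$\tau(a)=\sum_la_l(\one_{j_l}-\one_{i_l})$. Then
$\tau(a)\preceq\tau(k_1,..,k_w)=\g-\g^0$. By 3.2), the coefficient of $t^a$ in
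$\Psi(u_\mu)$ is either zero or an explicit rational multiple of
$u_{\mu+\tau(a)}$. If $\mu\prec\g^0$, then $\mu+\tau(a)\prec\g$. So all
coefficients of these $\Psi(u_\mu)$ are multiples of permitted inputs.

The coefficient of $t_1^{k_1}\cdots t_w^{k_w}$ in $\Psi(u_{\g^0})$ is a
{\em positive} rational multiple of $u_\g$. Indeed, each of the successive
derivations replaces one part $\l^0_h$, not replaced before, by $\l_h$. That part
is still present in the current multi-index, so the factor in 3.2) is positive.

By 3.4), $\Psi(u_{\g^0})=\Psi(\Theta)/\Psi(\Delta)$, and the constant term of
$\Psi(\Delta)$ is $\Delta$. This quotient is computed from the $\Psi(u_\mu)$,
$\mu\prec\g^0$, by $O(b(\g)^2)$ operations in the truncated ring. Each of them
costs $O(\kappa^2)$ operations on coefficients.\qed

\sect{4. The equations leave only polynomially many derivatives free.}

We use three kinds of patterns, whenever their blocks fit into $\{1,..,n\}$.
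In the first two, $t$ and $Y$ are positive integers, the only row block $P_1$ is
an initial interval of integers, and the only column block $P_2$ is the interval
which follows it.

\medskip\noindent
(I) \ With $X=9\d Y$: \ $|P_1|=t+1$, $e_1=tX^4$, $|P_2|=4t+1$, $e_2=4tX$.

\smallskip\noindent
(II) \ With $X=9Y$: \ $|P_1|=2\d tX$, $e_1=2\d t$, $|P_2|=tX^{2\d}$, $e_2=t$.

\smallskip\noindent
(III) \ The blocks are $P_j=\{2^{j-1}+1,..,2^j\}$, where
$2\leq j\leq r=\lfloor\log n\rfloor$, and the $e_j$ are arbitrary. The row blocks
are those with $j\leq J$, for some $J$ with $2\leq J<r$.

\medskip
Call a multi-index $\g$ {\em reducible} if $|\g|>d$, or if $\g\succeq\g^0$ for
the corner $\g^0$ of an admissible pattern of one of these kinds. Let $B$ be the
set of all other multi-indices. It depends only on $n,d,s,\d$. It contains 0, and
together with $\g$ it contains every $\mu\preceq\g$.

For positive integers $a,c,h$ we shall use the inequalities
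$$
4.1)\qquad \Big(\frac ca\Big)^a\leq\binom{a+c}{a}\leq
\Big(\frac{3(a+c)}{a}\Big)^a,\qquad
\binom{a+hc}{a}\leq\binom{a+c}{a}^h.
$$
The last one holds because a monomial of degree at most $hc$ in $a$ variables is
a product of $h$ monomials of degree at most $c$.

We begin with the multi-indices whose partitions are rectangles.

\st{Lemma 4.1.} {\it There exists $A=N^{O(\d^5)}$, $A\geq1$, such that
$\binom{m+e}{m}\leq A$ whenever $e\one_m\in B$.}

\pf For a pattern of kind (I), 4.1) gives $\nu_1,\nu_2\geq X^{4t}$ and
$$
\binom{M+\d E}{M}\leq\binom{2t+4\d tX}{2t}\leq(9\d X)^{2t}=X^{4t}/Y^{2t}.
$$
So the pattern is admissible if $Y^{2t}>s$. Its blocks lie in $\{1,..,7t\}$, and
its corner has degree at most $2tX^4$.

For a pattern of kind (II), we have $\nu_j\geq(|P_j|/e_j)^{e_j}=X^{2\d t}$ for
$j=1,2$, and
$$
\binom{M+\d E}{M}=\binom{2\d tX+\d t}{\d t}\leq(9X)^{\d t}=X^{2\d t}/Y^{\d t}.
$$
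So the pattern is admissible if $Y^{\d t}>s$. Its blocks lie in
$\{1,..,2tX^{2\d}\}$, and its corner has degree at most $3\d t$.

Now let $e\one_m\in B$; then $m,e\leq N$. Every multi-index of degree at most $e$
which is supported on $\{1,..,m\}$ lies below $e\one_m$. Therefore, for all
positive integers $t,Y$,
$$
4.2)\qquad m\geq7t,\quad e\geq2t(9\d Y)^4\quad\Longrightarrow\quad Y^{2t}\leq s,
$$
$$
4.3)\qquad m\geq2t(9Y)^{2\d},\quad e\geq3\d t\quad\Longrightarrow\quad
Y^{\d t}\leq s.
$$
Put $a=\min(m,e)$. If $a<7\d$, then $\binom{m+e}{m}\leq(2N)^{7\d}$. So assume
that $a\geq7\d$. Apply 4.2) with $Y=2$ and $t=\lfloor a/(2(18\d)^4)\rfloor$,
unless this $t$ is zero. In either case we get $a=O(\d^4\log N)$.

Suppose that $a=m$. Take $t=\lfloor m/7\rfloor$, so that $2t\leq m\leq14t$, and
$Y=\lfloor(e/2t)^{1/4}/(9\d)\rfloor$. Either $Y=0$ or 4.2) applies, so
$Y+1\leq2s^{1/(2t)}$. Hence $e/m\leq e/2t\leq(18\d)^4s^{2/t}$, and
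$$
\binom{m+e}{m}\leq\Big(\frac{6e}{m}\Big)^m\leq
\big(6(18\d)^4\big)^a\,s^{28}\leq N^{O(\d^5)}.
$$

Suppose that $a=e$. Take $t=\lfloor e/(3\d)\rfloor$, so that
$2t\leq e\leq6\d t$, and $Y=\lfloor(m/2t)^{1/(2\d)}/9\rfloor$. In the same way
4.3) gives $Y+1\leq2s^{1/(\d t)}$. Hence $m/e\leq m/2t\leq18^{2\d}s^{2/t}$, and
$$
\binom{m+e}{m}\leq\Big(\frac{6m}{e}\Big)^e\leq
\big(6\cdot18^{2\d}\big)^a\,s^{12\d}\leq N^{O(\d^5)}.\ \ \ \Box
$$

An arbitrary partition can be split into about $\log n$ nearly rectangular
pieces. Multiplying the bounds for the pieces would give only a quasipolynomial
estimate. The patterns of kind (III) bound the whole product at once.

\st{Proposition 4.2.} {\it The set $B$ has at most $N^{O(\d^6)}$ elements, and
$b(\g)\leq N^{O(\d^6)}$ for every $\g\in B$.}

\pf Let $\g\in B$ and $r=\lfloor\log n\rfloor$. For $0\leq j\leq r$ put
$$
e_j=\sum_{2^j\leq i<2^{j+1}}\g_i,
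$$
where $\g_i=0$ for $i>n$. Then $\g\succeq\sum_je_j\one_{2^j}$. For $j\geq2$ let
$\nu_j=\binom{2^{j-1}-1+e_j}{e_j}$, as for kind (III). Since
$e_j\one_{2^j}\in B$, Lemma 4.1 gives $\nu_j\leq A$.

Let $2\leq J<r$. The pattern of kind (III) with these $e_j$ and this $J$ has its
corner below $\g$, so it is not admissible. For this pattern $M\leq2^J$ and
$E\one_{2^J}\preceq\g$. By 4.1) and Lemma 4.1,
$$
\binom{M+\d E}{M}\leq\binom{2^J+E}{2^J}^\d\leq A^\d.
$$
Thus at least one of the products $\prod_{2\leq j\leq J}\nu_j$ and
$\prod_{J<j\leq r}\nu_j$ is at most $sA^\d$. We claim that
$$
4.4)\qquad \prod_{j=2}^r\nu_j\ \leq\ Z,\qquad\mbox{where }\ Z=s^2A^{2\d+1}.
$$
This is clear if the whole product is at most $sA^\d$. Otherwise, let $J$ be the
least index with $\prod_{2\leq j\leq J}\nu_j>sA^\d$. The product over $j<J$ is at
most $sA^\d$ by the choice of $J$. The product over $j>J$ is empty or is at most
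$sA^\d$ by what was just shown. Finally $\nu_J\leq A$, and 4.4) follows.

Put $\g^+=\sum_{j=0}^re_j\one_{\min(n,2^{j+1})}$, so that $\g\preceq\g^+$. For
$j\geq2$ we have $2^{j+1}\leq8(2^{j-1}-1)$. So by 3.1), 4.1) and 4.4),
$$
b(\g)\ \leq\ b(\g^+)\ \leq\ \prod_{j=0}^r\binom{2^{j+1}+e_j}{e_j}\ \leq\
(d+1)^6\prod_{j=2}^r\nu_j^8\ \leq\ (d+1)^6Z^8.
$$
The multi-index $\g^+$ depends only on $(e_0,..,e_r)$. So the same number bounds
the number of elements of $B$ with given $(e_0,..,e_r)$.

It remains to count these tuples. There are at most $(d+1)^2$ choices for
$e_0,e_1$. Since $\nu_j\geq e_j+1$, we have $\prod_{j\geq2}(e_j+1)\leq Z$. The
number of tuples $(e_2,..,e_r)$ with this property is at most
$$
\sum_{e_2,..,e_r\geq0}\ \frac{Z^2}{\prod_{j\geq2}(e_j+1)^2}\ \leq\ 2^rZ^2\ \leq\
nZ^2.
$$
Hence $|B|\leq n(d+1)^8Z^{10}$, and $Z\leq N^{O(\d^6)}$.\qed

\st{Theorem 4.3.} {\it If $f$ is of type $(s,\d)$ and of degree at most $d$, and
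$N\geq\max(n,d,s,2)$, then $L(f)\leq N^{O(\d^6)}$.}

\pf Let $B'$ be the set of multi-indices $\mu$ such that $\mu\preceq\g+\one_i$ for
some $\g\in B$ and some $i$. It contains $B$, and together with $\mu$ it contains
everything below $\mu$. By 3.1), $b(\g+\one_i)\leq(n+1)b(\g)$. So by Proposition
4.2 the number $|B'|$, and all the numbers $b(\mu)$ with $\mu\in B'$, are at most
$N^{O(\d^6)}$.

Let $\mu\in B'-B$. If $|\mu|>d$, then $u_\mu=0$. Otherwise choose an admissible
pattern with corner below $\mu$, and a minor $\Delta_\mu$ for it as in
Proposition 3.2. Proposition 3.3 gives a program which computes $u_\mu$ from the
$u_{\mu'}$, $\mu'\prec\mu$. Run these programs in any order compatible with
$\prec$. We get one program of size $N^{O(\d^6)}$, which computes all $u_\mu$,
$\mu\in B'$, from the $u_\g$, $\g\in B$, and which divides only by the
$\Delta_\mu$.

Fix a frame $g$ such that $v_1,..,v_n$ are linearly independent and all
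$\Delta_\mu(g)\neq0$. Evaluate the program at the frame
$$
g(x)=(v_0+x_1v_1+..+x_nv_n,\ v_1,..,v_n).
$$
Its inputs become $U_\g=\p^\g f_g$, $\g\in B$. Its results include all the
derivatives $\p_iU_\g=\p^{\g+\one_i}f_g$. Its divisors $\Delta_\mu(g(x))$ do not
vanish at $x=0$. So Lemma 2.1 gives a circuit of size $N^{O(\d^6)}$ for
$U_0=f_g$. Undoing the affine change of variables costs $O(n^2)$ more
operations.\qed

\st{Corollary 4.4.} {\it Part ii) of Theorem 0.2 holds.}

\pf The approximating polynomials have degree at most $m\d$. By i) and iii) of
Lemma 1.2 they are of type $(s(m+1),\d)$, and by ii) so is their limit. Apply
Theorem 4.3 with $N=2nms\d$.\qed

\st{Proposition 4.5.} {\it Given $n,d,s,\d$ and a black box for $f$, the circuit
of Theorem 4.3 can be found with probability at least $2/3$, using
$N^{O(\d^6)}$ evaluations, arithmetic operations and tests for zero.}

\pf The multi-indices below a given $\g$ can be listed by starting from 0 and
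adding unit vectors. A pattern of kind (I) or (II) whose corner has degree at most
$d$ is determined by $t,Y\leq N$. A pattern of kind (III) is determined by its
corner and by $J$. So in time polynomial in $N$ and $b(\g)$ we can decide whether
$\g$ is reducible, and find a pattern if one is needed. Starting from 0 and adding
unit vectors again, we list $B$, and then $B'$ with the patterns used in the
proof of Theorem 4.3.

The product of $\det(v_1,..,v_n)$ and of all the $\Delta_\mu$ is a nonzero
polynomial on $G$, of degree at most $D$ for an explicit $D=N^{O(\d^6)}$. Choose
the coordinates of $g$ independently and uniformly from $\{1,..,3D\}$. By the
Schwartz--Zippel lemma, this polynomial does not vanish at $g$ with probability
at least $2/3$. Assume that this is so.

For $\mu\in B'$, the number $u_\mu(g)$ is $\p^\mu[f_g]_{|\mu|}$. On polynomials of
degree at most $|\mu|$, the operator $\p^\mu$ coincides with the corresponding
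iterated finite difference with unit steps. So $u_\mu(g)$ is an explicit linear
combination of $\prod(\mu_i+1)\leq b(\mu)$ values of $[f_g]_{|\mu|}$ (compare
[FGS]). Each of these is found by interpolation from $d+1$ values of $f$ on a
line.

We now know the matrix $H'(g)$ of each pattern. It has the rank $\rho$ of
Proposition 3.2, and Gaussian elimination finds a minor of order $\rho$ which does
not vanish at $g$. By that proposition, this minor may be used as $\Delta_\mu$.
The remaining constructions, in Proposition 3.3 and Lemma 2.1, are explicit.\qed

\sect{5. The limit system of a sum of products has small complexity.}

Let $f\neq0$ be as in part i) of Theorem 0.2, and put $d=m\d$. By Lemma 1.1,
there are $q_{ij}\in K[x]$ of degree at most $\d$ such that the sum of the
products $T_i=\prod_{j=1}^mq_{ij}$, $1\leq i\leq k$, lies in $\O[x]$ and has
reduction $f$. Let $V$ be the $K$-span of the $T_i$. After renumbering,
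$T_1,..,T_r$ is a basis of $V$, where $1\leq r\leq k$. From now on we use only
that $f$ is the reduction of an element of $V\cap\O[x]$. So we may multiply the
$q_{ij}$, $i\leq r$, by nonzero constants from $K$, and assume that they lie in
$\O[x]$ and have nonzero reductions.

Take $y$ and $\Omega=(\a_1,..,\a_r)$ from Proposition 1.3. Move the origin to a
point of $\C^n$ at which $W_\Omega(\bar y)$ and all the $\bar q_{ij}$, $i\leq r$,
are nonzero. This changes $L(f)$ by at most $n$. The numbers $q_{ij}(0)$ are now
units of $\O$, and we rescale once more to get $q_{ij}(0)=1$. Then
$T_1\cdots T_r$ is a unit of $\O[[x]]$. For a tuple $\Omega'=(\o_1,..,\o_r)$ of
multi-indices of order at most $r$, put
$$
F_{\Omega'}=\frac{W_{\Omega'}(y)}{T_1\cdots T_r}\ \in\ \O[[x]].
$$
The basis $y$ shows that these series have limits. The basis $T_1,..,T_r$ shows
that their truncations have small type.

\st{Proposition 5.1.} {\it The polynomial $[\bar F_{\Omega'}]_{\leq d}$ is of
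type $(s,2k^2\d)$, where $s\leq(2mk\d)^{O(k^2)}$.}

\pf Let $c\in K$ be the determinant of the matrix which expresses $y$ in terms of
$T_1,..,T_r$. Then
$$
F_{\Omega'}=c\,\det\Big(\frac{\p^{\o_i}T_j}{T_j}\Big)_{ij}.
$$
By Leibniz's rule, $\p^\o T_j/T_j$ is a sum of $m^{|\o|}$ terms. Each of them is a
product of at most $|\o|$ quotients of the form $\p^\b q_{jl}/q_{jl}$. Expanding
the determinant, we write $F_{\Omega'}$ as a sum of at most $k!\,m^{k^2}$
fractions $p/Q$, where $p,Q\in K[x]$ have degree at most $k^2\d$ and $Q(0)=1$.

Let $\varphi(z)=\sum_{i=0}^d(1-z)^i$. Since $Q(0)=1$, we have
$[p/Q]_{\leq d}=[p\,\varphi(Q)]_{\leq d}$. The polynomial $p\,\varphi(Q)$ has
degree at most $d'=(d+1)k^2\d$. By interpolation in $t$, its truncation is a
$\C$-linear combination of the polynomials $p(tx)\varphi(Q(tx))$, $t=0,1,..,d'$.
By iii) of Lemma 1.2, each of these is of type $(d+1,2k^2\d)$ over $K$. Hence
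$[F_{\Omega'}]_{\leq d}$ is of type $(s,2k^2\d)$ over $K$, with
$$
s=k!\,m^{k^2}(d'+1)(d+1).
$$
The separate summands may have poles at $\e=0$, but $[F_{\Omega'}]_{\leq d}$ lies
in $\O[x]$. So ii) of Lemma 1.2 applies to it.\qed

\st{Corollary 5.2.} {\it Part i) of Theorem 0.2 holds.}

\pf Put $U_i=\p^{\a_i}f$, so that $U_1=f$. The common factor $T_1\cdots T_r$
cancels in the quotients of Wronskians, and 1.2) gives the first order system
$$
5.1)\qquad \p_lU_i=\sum_{j=1}^r
\frac{\bar F_{\Omega(j,\a_i+\one_l)}}{\bar F_\Omega}\ U_j,\qquad
1\leq i\leq r,\quad1\leq l\leq n.
$$
Here $\bar F_\Omega(0)\neq0$, and all the multi-indices have order at most $r$.
Replace the $nr^2+1$ series $\bar F_{\Omega'}$ in 5.1) by their truncations of
degree $d$. This changes the right sides only in degrees greater than $d$. By
Proposition 5.1 and Theorem 4.3, each truncation has complexity at most
$$
\Big((2nmk\d)^{O(k^2)}\Big)^{O((2k^2\d)^6)}=(2nmk\d)^{O(k^{14}\d^6)}.
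$$
We thus have a program of size $(2nmk\d)^{O(k^{14}\d^6)}$ which satisfies the
assumptions of Lemma 2.1. Since $\deg f\leq d$, that lemma gives a circuit of the
required size for $f=[U_1]_{\leq d}$.\qed

\bigskip
\begin{center}{\bf REFERENCES}\end{center}
{\parindent=0pt\parskip=2pt

{\bf [ASSS]}. \ Agrawal, M.; Saha, C.; Saptharishi, R.; Saxena, N. Jacobian hits
circuits: hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and depth-3
transcendence degree-$k$ circuits. {\it SIAM J. Comput.} 45 (2016).

{\bf [BCS]}. \ B\"urgisser, P.; Clausen, M.; Shokrollahi, M. A. {\it Algebraic
complexity theory.} Springer, 1997.

{\bf [BDI]}. \ Bl\"aser, M.; D\"orfler, J.; Ikenmeyer, C. On the complexity of
evaluating highest weight vectors. {\it Proc. CCC}, 2021.

{\bf [Be]}. \ Berkowitz, S. On computing the determinant in small parallel time
using a small number of processors. {\it Inform. Process. Lett.} 18 (1984),
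147--150.

{\bf [Bea]}. \ Bhardwaj, S.; Lakhani, F.; Mukhopadhyay, P.; Saptharishi, R.;
Shastri, P.; Sinhababu, A. K. Hitting sets from derivations: Waring rank and
noncommutative ABPs. {\it Preprint} arXiv:2609.34436.

{\bf [BNY]}. \ Binyamini, G.; Novikov, D.; Yakovenko, S. On the number of zeros
of Abelian integrals. {\it Invent. Math.} 181 (2010), 227--289.

{\bf [Bu]}. \ B\"urgisser, P. The complexity of factors of multivariate
polynomials. {\it Found. Comput. Math.} 4 (2004), 369--396.

{\bf [DDS]}. \ Dutta, P.; Dwivedi, P.; Saxena, N. Demystifying the border of
depth-3 algebraic circuits. {\it Proc. FOCS}, 2021.

{\bf [DL]}. \ Dutta, P.; Lysikov, V. Recent advances in debordering methods.
{\it Preprint} arXiv:2510.13049.

{\bf [FGS]}. \ Forbes, M.; Ghosh, S.; Saxena, N. Towards blackbox identity
testing of log-variate circuits. {\it Proc. ICALP}, 2018.

{\bf [GKKS]}. \ Gupta, A.; Kamath, P.; Kayal, N.; Saptharishi, R. Arithmetic
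circuits: a chasm at depth 3. {\it SIAM J. Comput.} 45 (2016).

{\bf [GKS]}. \ Garg, A.; Kayal, N.; Saha, C. Learning sums of powers of
low-degree polynomials in the non-degenerate case. {\it Proc. FOCS}, 2020;
arXiv:2004.06898.

{\bf [GKSS]}. \ Guo, Z.; Kumar, M.; Saptharishi, R.; Solomon, N. Derandomization
from algebraic hardness. {\it Proc. FOCS}, 2019; arXiv:1905.00091.

{\bf [Gr]}. \ Grigoriev, A. Uniform asymptotic bound on the number of zeros of
Abelian integrals. {\it Preprint}, arXiv, May 2003.

{\bf [Ka]}. \ Kayal, N. An exponential lower bound for the sum of powers of
bounded degree polynomials. {\it ECCC} TR12-081, 2012.

{\bf [KPT]}. \ Koiran, P.; Portier, N.; Tavenas, S. A Wronskian approach to the
real $\tau$-conjecture. {\it J. Symbolic Comput.} 68 (2015).

{\bf [KST]}. \ Kaplan, N.; Shpilka, A.; Tal, Y. PIT and reconstruction for sums
of powers. {\it Preprint} arXiv:2611.07106.

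{\bf [Ku]}. \ Kumar, M. On the power of border of depth-3 arithmetic circuits.
{\it ACM Trans. Comput. Theory} 12 (2020).

{\bf [MS]}. \ Mulmuley, K.; Sohoni, M. Geometric complexity theory I: an approach
to the P vs. NP and related problems. {\it SIAM J. Comput.} 31 (2001), 496--526.

{\bf [Ni]}. \ Nisan, N. Lower bounds for non-commutative computation.
{\it Proc. STOC}, 1991.

{\bf [Se]}. \ Seiler, W. M. {\it Involution. The formal theory of differential
equations and its applications in computer algebra.} Springer, 2010.

{\bf [ST]}. \ Shpilka, A.; Tal, Y. Polynomial identity testing and reconstruction
for depth-4 powering circuits of high degree. {\it Preprint} arXiv:2602.20832.

{\bf [Tav]}. \ Tavenas, S. Improved bounds for reduction to depth 4 and depth 3.
{\it Inform. and Comput.} 240 (2015), 2--11.

{\bf [Y]}. \ Yakovenko, S. Oscillation of linear ordinary differential equations:
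on a theorem of A. Grigoriev. {\it J. Dyn. Control Syst.} 12 (2006).

}
\end{document}
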